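# Pólya's inequalities and the sharp Weyl remainder on rough domains in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that both of Pólya's inequalities hold for all but finitely many eigenvalues of every bounded Lipschitz domain in $\mathbb R^d$, with a boundary correction of the order predicted by Weyl. On every open set of finite measure, every Dirichlet eigenvalue is at least $\pi/(2\sqrt3)=0.9068\ldots$ times Pólya's value. We remove the logarithm from Courant's remainder estimate. We also prove Berezin's inequality on arbitrary open sets for some Riesz exponents below one, with a correction term of optimal order.

## 1. Introduction

Let $d\ge2$ and let $\Omega\subset\mathbb R^d$ be open, of finite measure. Let $b_d$ be the volume of the unit ball, and put
$$L_d=(2\pi)^{-d}b_d,\qquad W(\lambda)=L_d|\Omega|\lambda^{d/2},\qquad \Lambda_j=\big(j/(L_d|\Omega|)\big)^{2/d}.$$
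The *index* of a quadratic form is the supremum of the dimensions of the subspaces on which it is negative definite. Let $N_D(\lambda)$ and $N_N(\lambda)$ be the index of $\int_\Omega(|\nabla u|^2-\lambda u^2)$ on $H^1_0(\Omega)$ and on $H^1(\Omega)$. They count the Dirichlet eigenvalues $\lambda_1\le\lambda_2\le\cdots$ and the Neumann min-max values $0=\mu_0\le\mu_1\le\cdots$ below $\lambda$. Pólya conjectured that $N_D\le W\le N_N$, that is, $\mu_j\le\Lambda_j\le\lambda_j$.

### Previous results

**Pólya's conjecture** is known for tiling domains [Po], for balls (see [FLPS]), for certain products [La], and for some other special shapes. Tang and Wang recently proved it for simply connected planar domains [TW]. For smooth domains at high energy, see [Iv, SF]. For Lipschitz domains, Jiang and Lin [JL] proved $N_D\le(1+\varepsilon)W$ above an explicit threshold.

**Universal bounds.** Berezin [Be] and Li–Yau [LY] give $\lambda_j\ge\frac d{d+2}\Lambda_j$, that is, $N_D\le(1+2/d)^{d/2}W$. Wang and Xie [WX] improved this constant in every dimension, and Speciel [Sp] obtained $\lambda_j\ge\frac23\Lambda_j$ in the plane. Kröger [Kr] proved $N_N\ge\frac2{d+2}W$.

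**The Weyl remainder** is $O(\lambda^{(d-1)/2})$ for smooth domains, by Seeley's theorem (see [Iv]). For Lipschitz domains, the best bound I know of is Courant's $O(\lambda^{(d-1)/2}\log\lambda)$ [Co, NS]. Frank and Larson [FL1] obtained two-term asymptotics on such domains for Riesz means of order $\gamma>0$, which excludes the counting function.

**Corrections to Berezin–Li–Yau.** Kovařík, Vugalter and Weidl [KVW] found a correction of almost optimal order for planar domains with $C^2$ boundary pieces. The optimal order is known for $\gamma\ge3/2$ [We], and for convex sets, where the inequality also extends to some $\gamma<1$ [FL2]. For general sets and $\gamma=1$, the known corrections have smaller order [Me, FLP, WX].

### New results

Constants $c,C>0$ depend only on $d$.

**Theorem 1.** *Let $\Omega$ be bounded and Lipschitz. For all sufficiently large $\lambda$,*
$$N_D(\lambda)+c|\partial\Omega|\lambda^{(d-1)/2}\le W(\lambda)\le N_N(\lambda)-c|\partial\Omega|\lambda^{(d-1)/2}.$$
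*In particular, $\mu_j<\Lambda_j<\lambda_j$ for all but finitely many $j$.*

In the next three theorems $\Omega$ is any open set of finite measure, assumed bounded in statements about $N_N$, and $\lambda>0$ is arbitrary.

**Theorem 2.** *We have $N_D\le K_dW$ and $N_N\ge k_dW$, where*
$$K_d=\frac{2b_{d-1}}{\sqrt d\,b_d}\Big(1+\frac1d\Big)^{\frac{d-1}2}<\sqrt{\frac{2e}\pi}=1.315\ldots,\qquad k_d=\frac{4b_{d-1}}{(d+1)b_d}.$$
*In particular, $\lambda_j\ge\frac{\pi}{2\sqrt3}\Lambda_j$ for all $j$ and $d$.*

Here $K_2=1.102\ldots$, $K_3=1.154\ldots$, $k_2=0.848\ldots$ and $k_3=3/4$. For comparison, the constraints used in [WX] admit the density $(1+|\xi|^2)^{-1}$ on a ball. They therefore cannot give a factor below $1.25$ for $d=2$, or below $e/2=1.359\ldots$ as $d\to\infty$.

Put
$$\omega(r)=\sup_{|h|\le r}|\Omega\triangle(\Omega+h)|,\qquad s(r)=|\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)<r\}|.$$
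The function $\omega$ is subadditive, and $\omega(r)\le r\operatorname{Per}(\Omega)$.

**Theorem 3.** *We have*
$$-C\lambda^{d/2}s(\lambda^{-1/2})\le N_D(\lambda)-W(\lambda)\le C\lambda^{d/2}\omega(\lambda^{-1/2}),$$
*and $N_N(\lambda)-W(\lambda)\ge-C\lambda^{d/2}\omega(\lambda^{-1/2})$. If $\Omega$ is bounded and Lipschitz, both counting functions equal $W(\lambda)+O(\lambda^{(d-1)/2})$ as $\lambda\to\infty$.*

By Theorem 1, this order is exact for every Lipschitz domain.

**Theorem 4.** *There is $\gamma_d\in(0,1)$ such that, for $\gamma_d\le\gamma\le1$,*
$$\sum_j(\lambda-\lambda_j)_+^\gamma\le\big(|\Omega|-c\,\omega(\lambda^{-1/2})\big)\int_{\mathbb R^d}(\lambda-|\xi|^2)_+^\gamma\frac{d\xi}{(2\pi)^d}.$$
*Consequently, $\sum_{j\le k}\lambda_j\ge\frac d{d+2}k\Lambda_k(1+ck^{-1/d})$ for all $k$.*

This gives the optimal order sought in [KVW], in all dimensions and without regularity. The full Pólya conjecture is not proved here, and the threshold in Theorem 1 is not explicit.

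### Method and notation

We treat one coordinate as time, as Laptev and Weidl did [LW], and count eigenvalues by a matrix Prüfer phase [Ba, At]. The speed of this phase is a trace proportional to the volume of the cross-section. Tang and Wang [TW] also count eigenphases by a trace, for a different unitary, built from planar complex analysis. Theorem 1 additionally uses a version of the Coifman–Meyer folding operators [CM].

By scaling we take $\lambda=1$. Put $n=d-1$ and $x=(t,y)\in\mathbb R\times\mathbb R^n$, and let $D_t$ be the section of a set $D$ at time $t$. Hilbert spaces are real and separable, and are complexified when convenient. All dependence on $t$ is measurable. For a family of operators or quadratic forms, write
$$|||S|||=\int\|S(t)\|_{\mathfrak S_1}\,dt,$$
where $\|\cdot\|_{\mathfrak S_1}$ is the trace norm. The Dirichlet statements of Theorems 2 and 3 pass from $\Omega\cap B_R$ to $\Omega$ as $R\to\infty$, so in proving them we assume $\Omega$ bounded.

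## 2. Two oscillation lemmas

Let $H$ be a Hilbert space and $I=[t_0,t_1]$. Let $\rho(t)$ be symmetric with $|||\rho|||<\infty$, and let $X(t)$ be antisymmetric and uniformly bounded.

**Lemma 5.** *Let $\mathcal V$ be a finite-dimensional space. Let $u\mapsto v$ be a linear map from $\mathcal V$ to $H^1_0(I;H)$, and let $q_t$ be an integrable family of quadratic forms on $\mathcal V$ with $\int q_t\,dt$ negative definite. Suppose that $\rho\ge0$ and that, for a.e. $t$ and all $u\in\mathcal V$, $p\in H$,*
$$2\langle p,v'-Xv\rangle-q_t(u)\le\langle\rho p,p\rangle+\langle\rho v,v\rangle .\tag{1}$$
*Then $\dim\mathcal V\le\frac1\pi\int\operatorname{Tr}\rho\,dt$.*

*Proof.* Conjugating by the orthogonal solution of $O'=XO$, we may assume $X=0$. Take finite-rank orthogonal projections $\pi_m\uparrow1$, restrict $p$ to $\pi_mH$, and replace $v$ by $\pi_mv$. The change in $\int\langle\rho v,v\rangle$ tends to zero, so for large $m$ it can be absorbed in $q_t$. We may thus assume $\dim H<\infty$ and, at arbitrarily small cost, $\rho\ge\varepsilon>0$.

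Taking $p=\rho^{-1}v'$ gives $\int\langle\rho^{-1}v',v'\rangle<\int\langle\rho v,v\rangle$ for $u\ne0$. By Arzelà–Ascoli, the second form is compact relative to the first. Hence the problem
$$v'=\mu\rho p,\qquad p'=-\mu\rho v,\qquad v(t_0)=v(t_1)=0$$
has at least $\dim\mathcal V$ eigenvalues $\mu\in(0,1)$.

Let $U'=i\mu\rho U$ with $U(t_0)=1$. Then $p+iv=Up(t_0)$. So the multiplicity of $\mu$ is at most $\dim\ker(Z-1)$, where $Z(\mu)=U(t_1)^TU(t_1)$ is unitary. By Duhamel's formula,
$$-iZ^*\partial_\mu Z=G+Z^*G^TZ,\qquad G=\int U^*\rho U\,dt>0 .$$
The eigenphases of the analytic family $Z(\mu)$ therefore start at $0$, increase strictly, and have sum $2\mu\int\operatorname{Tr}\rho$. For $0<\mu<1$ they meet $2\pi\mathbb Z$ at most $\frac1\pi\int\operatorname{Tr}\rho$ times in total. ∎

**Lemma 6.** *Let*
$$\ell_t(v,z)=\|B_1(t)z-B_2(t)v\|^2-\langle G(t)v,v\rangle,$$
*where $B_1,B_2$ are uniformly Hilbert–Schmidt and $G$ is uniformly bounded. Suppose there is a uniformly bounded linear map $z=z_t(v,p)$ such that, for a.e. $t$ and all $v,p\in H$,*
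$$2\langle p,z-Xv\rangle-\ell_t(v,z)\ge\langle\rho p,p\rangle+\langle\rho v,v\rangle.\tag{2}$$
*Then, for every dense subspace $H_0\subset H$, the form $\int\ell_t(v,v')\,dt$ has index at least $\frac1\pi\int\operatorname{Tr}\rho\,dt$ on $H^1(I)\otimes H_0$.*

*Proof.* Take $\pi_m\uparrow1$ with finite-dimensional ranges in $H_0$. Restrict $v,p$ to $\pi_mH$ and replace $z$ by $\pi_mz$. Since $B_1\pi_m\to B_1$ in Hilbert–Schmidt norm, the resulting error in (2) tends to zero in $|||\cdot|||$. So we may assume $\dim H<\infty$. Adding $\varepsilon|z|^2$ to $\ell_t$ does not increase the index and has arbitrarily small cost in (2). Thus we may also assume $\ell_t(0,z)\ge\varepsilon|z|^2$.

For $s\le0$, let
$$h(v,p)=\sup_z\big(2\langle p,z\rangle-\ell_t(v,z)\big)+s|v|^2.$$
The eigenfunctions of our form with eigenvalue $s$ are the solutions of $v'=\frac12\partial_ph$, $p'=-\frac12\partial_vh$ with $p=0$ at both ends. Let $(\mathbf v,\mathbf p)$ be the matrix solution with initial value $(1,0)$. Since $\mathbf v^T\mathbf p$ is symmetric, $Z=\mathbf v-i\mathbf p$ is invertible and $Z\bar Z^{-1}$ is unitary. Choose its eigenphases $\phi_j(t,s)$ continuously, with $\phi_j(t_0,s)=0$. The multiplicity of $s$ is the number of $j$ with $\phi_j(t_1,s)\in2\pi\mathbb Z$.

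Along solutions, $\langle v,p\rangle'=\ell_t(v,v')-s|v|^2$. For very negative $s$ this gives $\mathbf p\mathbf v^{-1}>0$ for all $t>t_0$, and hence $\phi_j\in(-\pi,0)$. By the intermediate value theorem, the index is at least
$$\frac1{2\pi}\sum_j\phi_j(t_1,0)=\frac1\pi\arg\det Z(t_1,0).$$

To differentiate $\arg\det Z$ at a given time, multiply $Z$ on the right by a constant real matrix so that it is unitary at that time. Then $\mathbf v\mathbf v^T+\mathbf p\mathbf p^T=1$, and $\mathbf v\mathbf p^T$ is symmetric. Summing (2) over the columns, the terms with $X$ cancel, and at $s=0$ we get
$$\partial_t\arg\det Z=\operatorname{Tr}(\mathbf p^T\mathbf v'-\mathbf v^T\mathbf p')=\sum_jh(v_j,p_j)\ge\operatorname{Tr}\rho.\qquad∎$$

## 3. Proof of Theorem 2

We identify functions of $\xi\in\mathbb R^n$ with Fourier multipliers on $L^2(\mathbb R^n)$. Let $P(t)$ be multiplication by $1_{\Omega_t}$.

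For $\tau>0$, put $a=(1+\tau^2-|\xi|^2)_+/(2\tau)$. In Lemma 5, let $\mathcal V$ be spanned by the eigenfunctions with $\lambda_j<1$, and take
$$q_t(u)=\int_{\Omega_t}(|\nabla u|^2-u^2),\qquad v=a^{1/2}u,\qquad\rho=a^{1/2}Pa^{1/2},\qquad X=0.$$
Since $Pu=u$ and $Pu_t=u_t$,
$$2\langle p,v'\rangle-\|u_t\|^2\le\|Pa^{1/2}p\|^2=\langle\rho p,p\rangle,$$
$$\|u\|^2-\|\nabla_yu\|^2\le2\tau\langle Pau,u\rangle-\tau^2\|u\|^2\le\|Pau\|^2=\langle\rho v,v\rangle.$$
So (1) holds, and
$$N_D(1)\le\frac{|\Omega|}{\pi(2\pi)^n}\int a\,d\xi=\frac{2b_n(1+\tau^2)^{(d+1)/2}}{(d+1)b_d\,\tau}\,W(1).$$
The choice $\tau^2=1/d$ gives $K_d$.

The inequality $\Gamma(x+\frac12)\le\sqrt x\,\Gamma(x)$ gives $K_d\le\sqrt{2/\pi}\,(1+1/d)^{d/2}<\sqrt{2e/\pi}$. Hence $K_d^{-2/d}>0.91$ for $d\ge6$. For $d=2,3,4,5$, the values of $K_d^{-2/d}$ are $\pi/(2\sqrt3)$, $0.908\ldots$, $0.918\ldots$ and $0.927\ldots$.

For $N_N$, let $H$ consist of the functions with frequencies in the unit ball. In Lemma 6 take
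$$B_1=P,\qquad B_2=X=0,\qquad\langle Gv,v\rangle=\int_{\Omega_t}(v^2-|\nabla_yv|^2).$$
Since $G\le1$, (2) holds with $z=p$ and $\rho=G$. Therefore
$$N_N(1)\ge\frac{|\Omega|}{\pi(2\pi)^n}\int(1-|\xi|^2)_+\,d\xi=k_dW(1).\qquad∎$$

## 4. Estimates with the exact Weyl constant

Put
$$\kappa=(1-|\xi|^2)_+^{1/2},\qquad\sigma=(|\xi|^2-1)_+^{1/2}.$$
Let $\Pi_0,\Pi_1,\Pi_2$ be the indicators of $|\xi|<1$, $1<|\xi|<3$ and $|\xi|>3$. Negative powers of $\kappa$ include the factor $\Pi_0$, and negative powers of $\sigma$ include $\Pi_1$. Thus $\kappa^{-1/2},\sigma^{-1/2}\in L^2(\mathbb R^n)$.

Write $\check m$ for the convolution kernel of a multiplier $m$. Then $\check\kappa(0)=\pi L_d$, so replacing $a$ by $\kappa$ gives the Weyl constant. We now estimate the errors that this creates.

### 4.1 Folding

Let $D\subset\mathbb R^d$ be bounded and open. A *folding* of $D$ consists of the following data.

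- A finite union $O$ of open boxes with disjoint closures.
- An involution $\iota$ of $O$ that interchanges $O\cap D$ and $O\setminus D$ up to null sets. It maps each box onto a box by $(t,y)\mapsto(t,gy)$, where $g$ is a Euclidean motion of $\mathbb R^n$.
- A Lipschitz function $\theta$ on $\mathbb R^d$, vanishing outside $O$, with $\theta\circ\iota=\theta$ and $|\nabla\theta|\le1$.

Theorems 3 and 4 need only $O=\emptyset$. In that case $P=1_D$ and $A=M=0$ below.

For $u$ on $D$, extended by zero, put
$$\mathcal Fu=\cos\theta\,u+\sin\theta\,u\circ\iota.$$
The two terms have disjoint supports, so $\mathcal F$ is an isometry on almost every section. The projection $P(t)=\mathcal F\mathcal F^*$ is
$$Pf=F_0f+\sin\theta\cos\theta\,f\circ\iota,\qquad F_0=1_D\cos^2\theta+1_{D^c}\sin^2\theta.$$
Put $Q=1-P$ and $Af=\theta_t(1-2\cdot1_D)\,f\circ\iota$. The operator $A$ is antisymmetric. For $u\in H^1_0(D)$ and $f\in H^1(\mathbb R^d)$, differentiation gives
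$$\begin{gathered}(\mathcal Fu)_t=\mathcal Fu_t+A\mathcal Fu,\qquad(\mathcal F^*f)_t=\mathcal F^*(f_t-Af),\\ \|\nabla_y\mathcal Fu\|^2=\|\nabla_yu\|^2+\|u\nabla_y\theta\|^2.\end{gathered}\tag{3}$$

Write $P=\sum_{i\ge0}F_ig_i$ and $A=\sum_{i\ge1}A_ig_i$. Here $g_0=1$, the indices $i\ge1$ label the boxes, and $g_i$ denotes composition with the corresponding motion. The $g_i$ commute with radial multipliers, and $\sum|F_i|+\sum|A_i|\le3$ pointwise.

Finally, put $T=\kappa^{1/2}P\kappa^{1/2}$. Since $\int F_0=|D|$,
$$\mathcal T:=\frac1\pi\int\operatorname{Tr}T\,dt=L_d|D|+\frac1{2\pi}\int_O\sin2\theta(x)\,\check\kappa(x-\iota x)\,dx.\tag{4}$$

### 4.2 Trace estimates

For $G\in L^1(\mathbb R^d)$ and $h\in\mathbb R^n$, let
$$\Delta_hG(t,y)=G(t,y-h)-G(t,y),\qquad\operatorname{osc}G=\sup_{|h|\le1}\|\Delta_hG\|_1.$$
Call a seminorm $[\cdot]$ on $L^1(\mathbb R^d)$ *slow* if for every $\varepsilon>0$ there is $C_\varepsilon$ such that
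$$[G]\le\varepsilon\|G\|_1+C_\varepsilon\operatorname{osc}G.\tag{5}$$
A slow seminorm is bounded by a multiple of $\|G\|_1$. Given one, put
$$\mathcal E=\sum_{i\ge0}\sup_{|h|\le1}[\Delta_hF_i]+\sum_{i\ge1}[A_i]+\int|\nabla\theta|^2.$$
Call a family $S(t)$ *negligible* if $|||S|||\le C\mathcal E$. Write $\operatorname{Sym}S=(S+S^*)/2$.

**Lemma 7.** *There is a slow seminorm, depending only on $d$, for which the following are negligible:*

(a) *the operators $\operatorname{Sym}(\kappa^{-1/2}P\kappa^{3/2})-T$, $\ \sigma^{-1/2}P\kappa^{3/2}$, $\ \operatorname{Sym}(\kappa^{1/2}A\kappa^{-1/2})$ and $\sigma^{-1/2}A\kappa^{1/2}$;*

(b) *the forms $\|\Pi_1P\kappa^{1/2}v\|^2$, $\ \|\Pi_2P\Pi_0v\|^2$ and $\|\Pi_2A\Pi_0v\|^2$;*

(c) *the form $\sum_i\int F_i\,(f\,g_if-\nabla_yf\cdot\nabla_yg_if)\,dy-\langle Tv,v\rangle$, where $f=\kappa^{-1/2}v$.*

*Proof.* **Step 1: a class of kernels.** Let $m(\xi,\eta)$ be a trace class kernel supported in $|\xi|,|\eta|\le3$. Let $m\{G\}(t)$ be the operator whose kernel in Fourier space is
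$$(2\pi)^{-n}m(\xi,\eta)\int G(t,y)e^{-iy\cdot(\xi-\eta)}dy.$$
For $m=m_1(\xi)m_2(\eta)$, this operator is $m_1Gm_2$. In general it is an integral of unitary conjugates of $m$, so
$$|||m\{G\}|||\le\|m\|_{\mathfrak S_1}\|G\|_1.$$

Fix a Schwartz function $\varphi$ on $\mathbb R^n$ with $\hat\varphi=1$ on the ball of radius $6$. Then
$$((\xi_l-\eta_l)m)\{G\}=-i\int\partial_l\varphi(h)\,m\{\Delta_hG\}\,dh.$$
Splitting $h$ into steps of length at most one gives
$$|||((\xi_l-\eta_l)m)\{G\}|||\le C\sup_{|h|\le1}|||m\{\Delta_hG\}|||.\tag{6}$$
Let $\mathcal K$ be the trace norm closure of the kernels $\sum_l(\xi_l-\eta_l)m_l$, with each $m_l$ as above. It is stable under multiplication by bounded functions of $\xi$ or of $\eta$. By (6), the seminorm $G\mapsto|||m\{G\}|||$ is slow for every $m\in\mathcal K$.

**Step 2: five members of $\mathcal K$.** Put $a=|1-|\xi|^2|^{1/2}$ and $b=|1-|\eta|^2|^{1/2}$. Consider, for $|\eta|<1$, the kernels
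$$m_1=\frac{b-a}{2(a+b)\sqrt{ab}},\qquad m_2=\frac{a-b}{2\sqrt{ab}}\qquad(|\xi|<1),$$
$$m_3=\frac{a^{-1/2}b^{3/2}}{a^2+b^2},\qquad m_4=\frac{b^{1/2}}{a^2+b^2},\qquad m_5=a^{-1/2}b^{1/2}\qquad(1<|\xi|<3).$$
Each satisfies $|(a\partial_a)^r(b\partial_b)^sm|\le C_{rs}(ab)^{-3/4}$ for bounded $a,b$. On a dyadic block $a\sim\alpha$, $b\sim\beta$, expand $m$ in an absolutely convergent Fourier series in $(a,b)$. Every term has rank one, and $\{\xi:a\sim\alpha\}$ has measure $O(\alpha^2)$. The block therefore has trace norm $O((\alpha\beta)^{1/4})$, which is summable.

So each kernel is the trace norm limit of its truncations to $a,b>\delta$. The function $|\xi|^2-|\eta|^2=(\xi-\eta)\cdot(\xi+\eta)$ equals $b^2-a^2$ in the first line and $a^2+b^2$ in the second. In every case, the quotient of the kernel by this function is smooth for $a,b\ge\delta$, so its truncation is trace class. Hence $m_1,\dots,m_5\in\mathcal K$.

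**Step 3: bounded frequencies.** The operators
$$\operatorname{Sym}(\kappa^{-1/2}P\kappa^{3/2})-T,\qquad\sigma^{-1/2}P\kappa^{3/2},\qquad\Pi_1P\kappa^{1/2}$$
have the form $\sum_im\{F_i\}g_i$, where $m$ is $|\xi|^2-|\eta|^2$ times $m_1$, $m_3$ and $m_4$ respectively. The form (c) arises in the same way from
$$m=\frac{1-\xi\cdot\eta}{\sqrt{ab}}-\sqrt{ab}=\frac{|\xi-\eta|^2}{2\sqrt{ab}}+(|\xi|^2-|\eta|^2)m_1.$$
In all four cases, $m$ is a sum of factors $\xi_l-\eta_l$ times members of $\mathcal K$, so (6) applies. The two operators in (a) that contain $A$ are $\sum_im_2\{A_i\}g_i$ and $\sum_im_5\{A_i\}g_i$.

Let $[\cdot]$ be the sum of $\operatorname{osc}$ and the finitely many slow seminorms just used. This proves (a) and (c). It also proves the first part of (b), because $\|\Pi_1P\kappa^{1/2}\|\le1$.

**Step 4: high frequencies.** Choose a Schwartz function $\psi$ on $\mathbb R^n$ with $\int\psi=1$ and with $\hat\psi$ supported in the unit ball. Let $G^\sharp=(1-\psi*)^2G$. Then
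$$\Pi_2G\Pi_0=\Pi_2G^\sharp\Pi_0,\qquad\|G^\sharp\|_1\le C\sup_{|h|\le1}\operatorname{osc}\Delta_hG\le C\operatorname{osc}G.$$
Since $\sum|F_i^\sharp|\le C$ pointwise,
$$\int\|\Pi_2P\Pi_0\|_{\mathfrak S_2}^2dt\le C\int\Big(\sum_i|F_i^\sharp|\Big)^2dx\le C\sum_i\|F_i^\sharp\|_1\le C\mathcal E.$$
The same argument applies to $A$. ∎

We will also use two elementary facts. For $V\ge0$ and $m\in L^2(\mathbb R^n)$, the form $\int V|mv|^2dy$ has norm $|||\cdot|||$ at most $\|m\|_2^2\int V$. Also, a negligible form in $(v,p)$ is bounded in absolute value by $\langle Ev,v\rangle+\langle Ep,p\rangle$ for some negligible $E\ge0$.

From now on, $X$ is the antisymmetric part of $\kappa^{1/2}A\kappa^{-1/2}$. In the next two propositions $V$ is a function on $D$ with $0\le V\le1$, and we include $\int V$ in $\mathcal E$.

### 4.3 The upper bound

**Proposition 8.** *Suppose that $V=0$ or $O=\emptyset$. The index of $\int_D(|\nabla u|^2-(1+V)u^2)$ on $H^1_0(D)$ is at most $\mathcal T+C\mathcal E$.*

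*Proof.* Let $\mathcal V$ be a finite-dimensional negative subspace, and let $q_t$ be the integral of the same expression over $D_t$. Put
$$f=\mathcal Fu,\qquad f_i=\Pi_if,\qquad h=\mathcal Fu_t,\qquad v=\kappa^{1/2}f,\qquad\tilde V=V+|\nabla\theta|^2\le1,$$
and let $r_t=\|\partial_tf_1\|^2+\|\sigma f_1\|^2$. Since $Pf=f$,
$$\|f\|^2-\|\nabla_yf\|^2=\langle f,P\kappa^{3/2}v\rangle-\|\sigma f\|^2.$$
Use (3), the identity $Ph=h$, and the bounds
$$\|\partial_tf_1\|^2\le2\|\Pi_1h\|^2+2\|\theta_tf\|^2,\qquad\|\sigma f_2\|^2\ge8\|f_2\|^2.$$
With $Y=P\kappa^{3/2}v-2A\kappa^{1/2}p$, we obtain
$$\begin{aligned}2\langle p,v'\rangle-q_t+\tfrac14r_t\le{}&\Big(2\langle P\kappa^{1/2}p,h\rangle-\|h\|^2+\tfrac12\|\Pi_1h\|^2\Big)\\&+\langle f,Y\rangle+\langle\tilde Vf,f\rangle-8\|f_2\|^2.\end{aligned}$$
We estimate the terms by Lemma 7.

- The parenthesis is at most $\langle Tp,p\rangle+\|\Pi_1P\kappa^{1/2}p\|^2$, and the second term is negligible.
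- Since $f_0=\kappa^{-1/2}v$, we have $\langle f_0,Y\rangle=\langle Tv,v\rangle+2\langle p,Xv\rangle$ up to a negligible form.
- We have $\langle f_2,Y\rangle\le\|f_2\|^2+\|\Pi_2Y\|^2$, and the second term is negligible.
- The map $Z(v,p)=\sigma^{-1/2}Y$ is negligible. With $\phi=\sigma^{1/2}f_1$, polar decomposition gives $\langle f_1,Y\rangle\le\langle|Z^*|\phi,\phi\rangle+\langle|Z|(v,p),(v,p)\rangle$.
- We have $\langle\tilde Vf,f\rangle\le3\langle\tilde Vf_0,f_0\rangle+3\langle\tilde Vf_1,f_1\rangle+3\|f_2\|^2$, and the first term is negligible.

The family $K=|Z^*|+3\sigma^{-1/2}\tilde V\sigma^{-1/2}$ is nonnegative and negligible. We have shown that (1) holds with $\rho=T+E$, for a negligible $E\ge0$, and with $q_t$ replaced by
$$\hat q_t=q_t-\tfrac14r_t+\langle K\phi,\phi\rangle.$$

Let $r=\int r_t\,dt$. The one-dimensional Sobolev inequality, applied at each frequency, gives $\|\phi(t)\|^2\le r/2$ for every $t$. Expanding $K(t)$ in rank-one terms, we see that the trace of the form $\int\langle K\phi,\phi\rangle dt$ relative to $r$, on $\mathcal V/\ker r$, is at most $\frac12|||K|||$. This form is therefore at most $r/4$ on a subspace of $\mathcal V$ of codimension at most $2|||K|||$. On that subspace $\int\hat q_t\,dt$ is negative definite, and Lemma 5 applies. ∎

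### 4.4 The lower bound

For $f=\kappa^{-1/2}v$, put
$$U=\cos\theta\,\nabla_yf+\sin\theta\,\nabla_y(f\circ\iota),\qquad u^\perp=\cos\theta\,f\circ\iota-\sin\theta\,f,$$
and define a symmetric operator $M(t)$ by
$$\langle Mv,v\rangle=2\int_{(D\cap O)_t}u^\perp\,\nabla_y\theta\cdot U\,dy.$$

**Proposition 9.** *Suppose that $E'(t)\ge0$ and $-M\le2\kappa^{1/2}Q\kappa^{1/2}+E'$. The index of $\int_D(|\nabla u|^2-(1-V)u^2)$ on $H^1(D)$ is at least*
$$\mathcal T-C\mathcal E-\frac1\pi\int\operatorname{Tr}(M+E')\,dt.$$

*Proof.* Let $H=\Pi_0L^2(\mathbb R^n)$, and let $H_0$ be the domain of $\kappa^{-1/2}$ in $H$. Use the trial functions $u=\mathcal F^*f$ with $f=\kappa^{-1/2}v$. By (3), their energy is $\int\ell_t(v,v')\,dt$, where
$$\ell_t(v,z)=\|P(\kappa^{-1/2}z-Af)\|^2-\langle Gv,v\rangle,\qquad\langle Gv,v\rangle=\int_{D_t}\big((1-V)u^2-|\nabla_yu|^2\big).$$
We have $\nabla_yu=U+u^\perp\nabla_y\theta$, and $\int_{D_t}(u^2-|U|^2)$ is the sum in Lemma 7(c). Hence $G=T-M$ up to a negligible family.

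Choose $z=\kappa p+\kappa^{1/2}Af$. Then $\kappa^{-1/2}z-Af=\kappa^{1/2}p-(1-\Pi_0)Af$. The forms $\|Af\|^2$ and $\|(1-\Pi_0)P\kappa^{1/2}p\|^2$ are negligible. So, up to a negligible form,
$$2\langle p,z-Xv\rangle-\ell_t(v,z)=\langle Tp,p\rangle+2\|Q\kappa^{1/2}p\|^2+\langle(T-M)v,v\rangle.$$
Thus (2) holds with $\rho=T-M-E'-E$ for a negligible $E$. Apply Lemma 6. ∎

## 5. Proofs of Theorems 3 and 4

**Proof of Theorem 3.** Take $D=\Omega$, $O=\emptyset$ and $V=0$. Then $\mathcal T=W(1)$, $M=0$ and $\mathcal E\le C\omega(1)$. Propositions 8 and 9 give the two bounds involving $\omega$.

For the lower bound on $N_D$, let $\chi=\min(1,\operatorname{dist}(\cdot,\Omega^c))$ and $S=\{0<\chi<1\}$. Repeat the proof of Proposition 9 with the trial functions $\chi f\in H^1_0(\Omega)$, using
$$|\nabla(\chi f)|^2-\chi^2f^2\le1_\Omega(|\nabla f|^2-f^2)+1_S(|\nabla f|^2+3f^2).$$
For $z=\kappa p$, the extra terms give a form in $(v,p)$ whose norm $|||\cdot|||$ is at most $C|S|=Cs(1)$.

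It remains to bound $N_N$ from above on $k\Omega$, where $\Omega$ is Lipschitz and $k\to\infty$. Put
$$\vartheta=\min\big(\tfrac\pi2,\operatorname{dist}(\cdot,\partial(k\Omega))\big),\qquad S=\{x\in k\Omega:\vartheta<\tfrac\pi2\},$$
so that $|S|=O(k^n)$. With $u_1=u\sin\vartheta\in H_0^1(k\Omega)$ and $u_2=u\cos\vartheta$,
$$\int(|\nabla u|^2-u^2)=\sum_{i=1}^2\int\big(|\nabla u_i|^2-(1+1_S)u_i^2\big).$$
By Proposition 8, the first form has index at most $L_d|k\Omega|+O(k^n)$. Cover $S$ by $O(k^n)$ uniformly Lipschitz subdomains of $k\Omega$, of small fixed diameter and with bounded overlap. By Poincaré's inequality, the second form is nonnegative when $u_2$ has mean zero on each of them. So its index is $O(k^n)$. ∎

**Proof of Theorem 4.** Let $\delta=W-N_D$. Let $\Pi$ project onto the eigenfunctions with $\lambda_j<1$, and put $e_\xi=(2\pi)^{-d/2}e^{i\xi\cdot x}1_\Omega$ for $\xi\in\mathbb R^d$. Since $\sum_j(1-\lambda_j)_+=\int(1-|\xi|^2)\|\Pi e_\xi\|^2d\xi$, we have
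$$\int_0^1\delta=\int_{|\xi|<1}(1-|\xi|^2)\|(1-\Pi)e_\xi\|^2d\xi+\int_{|\eta|>1}(|\eta|^2-1)\|\Pi e_\eta\|^2d\eta.$$
Write $\langle e_\eta,e_\xi\rangle=\langle\Pi e_\eta,e_\xi\rangle+\langle e_\eta,(1-\Pi)e_\xi\rangle$. Apply Plancherel's theorem in $\xi$ to the first term and in $\eta$ to the second. This gives
$$\iint_{|\xi|<1<|\eta|}\min(1-|\xi|^2,|\eta|^2-1)\,|\langle e_\eta,e_\xi\rangle|^2d\xi\,d\eta\le2\int_0^1\delta.$$

Fix $\zeta=\eta-\xi$ and put $r=\min(|\zeta|,1)$. Consider the $\xi$ with $r/8<1-|\xi|<r/4$ that make an angle at most $\pi/3$ with $\zeta$. They fill a set of measure at least $cr$, and they satisfy $|\xi+\zeta|\ge1+r/4$. Hence
$$\int_0^1\delta\ge c\int\min(|\zeta|^2,1)|\widehat{1_\Omega}(\zeta)|^2d\zeta\ge c\,\omega(1).$$
The last step is Plancherel's theorem for $1_{\Omega+h}-1_\Omega$.

For $\mu\le1$, Theorem 3 and subadditivity give $\delta(\mu)\ge-C\omega(1)$. So for $0<\gamma\le1$,
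$$\gamma\int_0^1\delta(\mu)(1-\mu)^{\gamma-1}d\mu\ge\gamma\int_0^1\delta-C(1-\gamma)\omega(1)\ge\big(c\gamma-C(1-\gamma)\big)\omega(1).$$
The left side is the semiclassical expression minus $\sum_j(1-\lambda_j)_+^\gamma$. This proves the first claim for $\gamma$ close to $1$.

Taking $\gamma=1$ and $\lambda=\Lambda_k$, we obtain
$$\sum_{j\le k}\lambda_j\ge k\Lambda_k-\sum_j(\Lambda_k-\lambda_j)_+\ge\frac d{d+2}k\Lambda_k\Big(1+c\,\frac{\omega(\Lambda_k^{-1/2})}{|\Omega|}\Big).$$
If $|B_R|=2|\Omega|$, averaging $|\Omega\cap(\Omega+h)|$ over $h\in B_R$ shows that $\omega(R)\ge|\Omega|$. Subadditivity then gives $\omega(\Lambda_k^{-1/2})\ge ck^{-1/d}|\Omega|$. ∎

## 6. Proof of Theorem 1

We work on $k\Omega$ at energy $1$, with $k\to\infty$. Most of the boundary consists of almost flat faces. We fold the faces parallel to the time axis by reflection, which produces Weyl's boundary term. We fold every other face onto the opposite face of a copy of $-k\Omega$, at negligible cost.

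### 6.1 Covering the boundary by boxes

A *box of width $w$* is a set given, in some orthonormal coordinates, by $|z_i|<w^2/2$ for $i\le n$ and $|z_d|<w$. Its *face* is the section $z_d=0$, of area $w^{2n}$. Its *lateral boundary* is the part of its boundary where some $|z_i|=w^2/2$, $i\le n$.

The box is *vertical* if its face is parallel to the $t$-axis. It is *adapted* if, within the box,
$$\{z_d<-1/w\}\subset k\Omega\subset\{z_d<0\}.$$

**Lemma 10.** *For each large $w_0$ there are $c_0=c_0(d,w_0)>0$ and a rotation of $\Omega$ with the following property. Let $w_1>w_0$ and $\delta>0$. For all large $k$ there is a family of adapted boxes with disjoint closures, consisting of vertical boxes of width $w_0$ and boxes of width $w_1$, whose total face areas $S_0$ and $S_1$ satisfy*
$$S_0\ge c_0k^n|\partial\Omega|,\qquad k^n|\partial\Omega|\le\sum_{i=0}^1(1+C/w_i)S_i+\delta k^n.$$

*Proof.* Let $\varepsilon=cw_0^{-3}$ with $c$ small. Let $\Gamma_0$ be the part of $\partial\Omega$ where the unit normal satisfies $|\nu_t|<\varepsilon$. By averaging over rotations, we may assume that $|\Gamma_0|\ge c'\varepsilon|\partial\Omega|$, with $c'=c'(d)>0$.

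By Vitali's theorem, all but an arbitrarily small part of $\partial\Omega$ lies in finitely many disjoint open balls, in each of which $\Omega$ is the subgraph of a Lipschitz function. Apply the theorems of Rademacher, Egorov and Lusin. Each function is then uniformly differentiable, with uniformly continuous gradient, at the points of a compact set $K$ that omits an arbitrarily small part of its base.

Dilate by $k$ and divide each base into cubes of a large fixed side $\ell$. Over a cube that meets $kK$, the boundary lies within $o(1)$ of its tangent plane at a point over $kK$, uniformly in the cube. The part of this plane over the cube is a parallelepiped. Call it *steep* if $|\nu_t|<2\varepsilon$. Up to an arbitrarily small multiple of $k^n$, the parallelepipeds have total area at least $k^n|\partial\Omega|$, and the steep ones have total area at least $k^n|\Gamma_0|$.

Put a grid of side $w^2+2$ on each parallelepiped, with $w=w_0$ if it is steep and $w=w_1$ otherwise. Discard the cells within distance $C_\Omega w^2$ of its edge. This loses a fraction $O_\Omega(w_1^2/\ell)$ of the area.

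Centre a box on each remaining cell and move it outward by $1/(2w)$. In the steep case, also rotate it about its centre to make it vertical. This rotation moves its points by less than $1/(8w_0)$. For large $k$ the boxes are adapted and have disjoint closures. Their faces occupy a fraction $1-O(w^{-2})$ of the cells. ∎

The unit neighbourhood of $\partial(k\Omega)$ has volume $(2+o(1))k^n|\partial\Omega|$ by [Fe, 3.2.39]. Its part in the slab $|z_d|<2$ of an adapted box has volume at least twice the face area. Hence
$$S_0+S_1\le(1+o(1))k^n|\partial\Omega|,$$
and the part of this neighbourhood outside all the slabs has volume at most
$$C(S_0/w_0+S_1/w_1)+2\delta k^n+o(k^n).\tag{7}$$

### 6.2 The folding

Let $\Omega'$ be the union of $k\Omega$ and the halves $z_d<0$ of all the boxes. Then
$$|\Omega'\setminus k\Omega|\le S_0/w_0+S_1/w_1.$$
Let $B_1,\dots,B_m$ be the boxes of width $w_1$, and let $\tau_i$ be the time coordinate of the centre of $B_i$.

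Fix a large integer $J$. For each $\alpha\in\{1,\dots,J\}^m$, take one translate $\Omega_\alpha^+$ of $\Omega'$ and one translate $\Omega^-_\alpha$ of $-\Omega'$. Both translations have time component $2\sum_i\alpha_i\tau_i$. Choose the $y$-components so that all the copies are very far apart, and let $D$ be their union.

On each box of width $w_0$, let $\iota$ be the reflection in its face. If $\alpha_i<J$, let $\iota$ interchange, by translation, the copy of $B_i$ belonging to $\Omega^+_\alpha$ and the copy of $-B_i$ belonging to $\Omega^-_{\alpha+e_i}$. This translation preserves $t$ and interchanges $D$ with its complement. A fraction $1/J$ of the boxes of width $w_1$ remain unpaired. Let $O$ be the union of all the other boxes.

Fix a smooth nondecreasing function $\Theta$ with $\Theta=0$ on $(-\infty,-\frac12]$ and $\Theta(s)+\Theta(-s)=\pi/2$. On a box of $O$ of width $w$, put
$$\theta=\pm\min(1,\text{distance to the lateral boundary})\,\Theta(-|z_d|/w).$$
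Take the minus sign for the Dirichlet problem and the plus sign for the Neumann problem. For large $w_0$ this defines a folding. At distance more than $1$ from the lateral boundary, the coefficients in the $i$-th box are
$$F_0=\cos^2\Theta(z_d/w),\qquad F_i=\pm\tfrac12\sin2\Theta(z_d/w),\qquad A_i=\mp\partial_t\big(\Theta(z_d/w)\big).\tag{8}$$
They are smooth across the face and vary on the scale $w$.

Below, $\epsilon(w)$ denotes quantities that depend only on $d$ and $w$ and tend to $0$ as $w\to\infty$. We write $\mathsf a=w^{2n}$ for the face area.

### 6.3 The main term and the error $\mathcal E$

The translated pairs contribute arbitrarily little to (4) once the copies are far enough apart.

For a reflected box, $x-\iota x=2z_d\nu$ with a unit vector $\nu\in\mathbb R^n$. The Bessel formula for $\check\kappa$ gives $|\check\kappa(y)|\le C(1+|y|)^{-3/2}$, and Fourier inversion gives $\int_{\mathbb R}\check\kappa(s\nu)\,ds=\pi L_n$. By dominated convergence, such a box contributes
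$$\pm\tfrac14L_n\mathsf a+O(\epsilon(w)\mathsf a)\tag{9}$$
to $\mathcal T$.

The points within bounded distance of the lateral boundary of a box have volume $O(\mathsf a/w)$. Hence, on each box of $O$,
$$\int|\nabla\theta|\le C\mathsf a,\qquad\int|\nabla\theta|^2\le C\mathsf a/w.$$
The *core* of a box is the set of its points at distance more than $2$ from its boundary. For a box of $O$ and $|h|\le1$, let $G$ be any of $\Delta_hF_i$, $A_i$ and $1_{\rm core}\Delta_hF_0$. By (8), $\|G\|_1\le C\mathsf a$ and $\operatorname{osc}G\le C\mathsf a/w$. So (5) gives $[G]\le\epsilon(w)\mathsf a$.

The remaining part of $\Delta_hF_0$ is bounded by $1$. It is supported near the lateral boundaries, in the slabs of the unpaired boxes, and in the copies of the set measured in (7). Therefore $\mathcal E$, divided by the number of copies, is at most
$$\mathcal R:=\epsilon(w_0)S_0+\epsilon(w_1)S_1+CS_1/J+C\delta k^n+o(k^n).$$
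We enlarge $\epsilon$ and $C$ in $\mathcal R$ when needed. Proposition 8, (9) and domain monotonicity now give
$$N_D(k^2)\le W(k^2)-\tfrac14L_nS_0+\mathcal R.\tag{10}$$

### 6.4 The Neumann problem

Let $D_0\subset D$ be the union of the copies of $\pm k\Omega$, and let $V=1_{D\setminus D_0}$. Then
$$\int_{D_0}(|\nabla u|^2-u^2)\le\int_D\big(|\nabla u|^2-(1-V)u^2\big),$$
and $\int V$ is at most $\mathcal R$ per copy. To apply Proposition 9, we must estimate $M$.

**The trace of $M$.** Put $\beta=\kappa^{-1}\in L^1(\mathbb R^n)$. Since $\nabla\check\beta(0)=0$,
$$\int|\operatorname{Tr}M|\,dt\le C\int_O|\nabla\theta|\,|\nabla\check\beta(x-\iota x)|\,dx.$$
The function $\nabla\check\beta$ is bounded and tends to zero at infinity. So a reflected box contributes at most $\epsilon(w)\mathsf a$, and the translated pairs contribute arbitrarily little.

**The choice of $E'$.** On $D\cap O$ we have $|u^\perp|^2=|Qf|^2+|Qf|^2\circ\iota$. Hence
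$$|\langle Mv,v\rangle|\le C\int_{O_t}|\nabla\theta|\,\big(|\nabla_yf|+|\nabla_yf|\circ\iota\big)\,|Qf|\,dy.\tag{11}$$
By density, there are real radial multipliers $m_w$ such that
$$\operatorname{supp}\check m_w\subset\{|y|\le w^{1/4}\},\qquad\|\check m_w\|_1\le w^{1/4},\qquad\|\kappa^{-1/2}-m_w\kappa^{1/2}\|_2\le\epsilon(w).$$
On the boxes of width $w$, write
$$Qf=m_wQ\kappa^{1/2}v+Rv,\qquad R=Q(\kappa^{-1/2}-m_w\kappa^{1/2})-(Pm_w-m_wP)\kappa^{1/2}.$$

The first term contributes to (11) at most
$$\|Q\kappa^{1/2}v\|^2+Cw^{1/2}\int|\nabla\theta|^2|\nabla_yf|^2dy,$$
where the integral is over these boxes. The last form has norm $|||\cdot|||$ at most $Cw^{-1/2}\mathsf a$ per box.

For the second term, consider the functional $v\mapsto Rv(x)$ at $x\in\operatorname{supp}\theta$. Its norm is always at most $Cw^{1/4}$. By (8), it is at most $C\epsilon(w)+Cw^{-1/2}$ if $x$ is at distance more than $w^{1/4}+1$ from the lateral boundary. The integral of $|\nabla\theta|$ over the remaining points of a box is $O(\mathsf a/w)$.

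The functionals $v\mapsto\nabla_yf(x)$ are uniformly bounded. Moreover, for linear functionals $l_1,l_2$, the product $|l_1(v)||l_2(v)|$ is bounded by a nonnegative quadratic form of trace $\|l_1\|\|l_2\|$. So the contribution of $Rv$ to (11) is bounded by a nonnegative form whose norm $|||\cdot|||$ is at most $\epsilon(w)\mathsf a$ per box.

There are two widths. Hence $-M\le2\kappa^{1/2}Q\kappa^{1/2}+E'$, with $|||E'|||$ at most $\mathcal R$ per copy. Proposition 9 and (9) give
$$N_N(k^2)\ge W(k^2)+\tfrac14L_nS_0-\mathcal R.\tag{12}$$

### 6.5 Conclusion

Choose $w_0=w_0(d)$ so that $\epsilon(w_0)\le L_n/16$. This fixes $c_0=c_0(d)$. Then choose $w_1$ and $J$ large and $\delta$ small. Since $S_0\ge c_0k^n|\partial\Omega|$ and $S_1\le2k^n|\partial\Omega|$, we have $\mathcal R\le L_nS_0/8$ for all large $k$. Now (10) and (12) prove Theorem 1, with $c=c_0L_n/8$. ∎

## References

[At] F. V. Atkinson, *Discrete and Continuous Boundary Problems*, Academic Press, 1964.

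[Ba] J. H. Barrett, A Prüfer transformation for matrix differential equations, Proc. Amer. Math. Soc. 8 (1957).

[Be] F. A. Berezin, Covariant and contravariant symbols of operators, Izv. Akad. Nauk SSSR Ser. Mat. 36 (1972).

[CM] R. Coifman, Y. Meyer, Remarques sur l'analyse de Fourier à fenêtre, C. R. Acad. Sci. Paris 312 (1991).

[Co] R. Courant, Über die Eigenwerte bei den Differentialgleichungen der mathematischen Physik, Math. Z. 7 (1920).

[Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[FL1] R. L. Frank, S. Larson, Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains, Invent. Math. 241 (2025).

[FL2] R. L. Frank, S. Larson, Semiclassical inequalities for Dirichlet and Neumann Laplacians on convex domains, Comm. Pure Appl. Math. 79 (2026).

[FLP] R. L. Frank, S. Larson, P. Pfeiffer, Improved semiclassical eigenvalue estimates for the Laplacian and the Landau Hamiltonian, arXiv:2502.02388.

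[FLPS] N. Filonov, M. Levitin, I. Polterovich, D. A. Sher, Pólya's conjecture for Euclidean balls, Invent. Math. 234 (2023). For higher-dimensional Neumann balls, see their arXiv:2607.29305 and Y. Li, arXiv:2607.25958.

[Iv] V. Ivrii, 100 years of Weyl's law, arXiv:1608.03963.

[JL] R. Jiang, F. Lin, Pólya's conjecture up to ε-loss and quantitative estimates for the remainder of Weyl's law, arXiv:2507.04307.

[Kr] P. Kröger, Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space, J. Funct. Anal. 106 (1992).

[KVW] H. Kovařík, S. Vugalter, T. Weidl, Two-dimensional Berezin–Li–Yau inequalities with a correction term, Comm. Math. Phys. 287 (2009).

[La] A. Laptev, Dirichlet and Neumann eigenvalue problems on domains in Euclidean spaces, J. Funct. Anal. 151 (1997).

[LW] A. Laptev, T. Weidl, Sharp Lieb–Thirring inequalities in high dimensions, Acta Math. 184 (2000).

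[LY] P. Li, S.-T. Yau, On the Schrödinger equation and the eigenvalue problem, Comm. Math. Phys. 88 (1983).

[Me] A. Melas, A lower bound for sums of eigenvalues of the Laplacian, Proc. Amer. Math. Soc. 131 (2003).

[NS] Yu. Netrusov, Yu. Safarov, Weyl asymptotic formula for the Laplacian on domains with rough boundaries, arXiv:math/0310093.

[Po] G. Pólya, On the eigenvalues of vibrating membranes, Proc. London Math. Soc. 11 (1961). The Neumann case was completed by R. Kellner, Amer. Math. Monthly 73 (1966).

[SF] Yu. Safarov, N. Filonov, Asymptotic estimates of the difference between the Dirichlet and Neumann counting functions, Funct. Anal. Appl. 44 (2010).

[Sp] R. Speciel, Planar Dirichlet eigenvalue bounds from a trace identity, arXiv:2610.05636.

[TW] Q. Tang, Z. Wang, Strict Dirichlet Pólya inequality for simply connected planar domains, arXiv:2610.13139. The Neumann companion, for Lipschitz domains, is arXiv:2612.14211.

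[We] T. Weidl, Improved Berezin–Li–Yau inequalities with a remainder term, arXiv:0711.4925.

[WX] Y. Wang, H. Xie, Improved Berezin–Li–Yau bounds for Dirichlet eigenvalues via Fourier coupling and frequency concentration, arXiv:2611.01741; see also arXiv:2609.23923.
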